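# Small-time global null controllability of quasilinear heat equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the equation $y_t-\operatorname{div}(a(y)\nabla y)=u\mathbb 1_\omega$ is small-time globally null controllable, in any dimension and from any nonempty open set $\omega$, when $a$ lies between two positive constants and is Hölder continuous at $0$. The result also covers the two-phase Stefan problem. The proof follows the strategy used by Marbach and Robin for Burgers' equations: a large reference trajectory, a comparison estimate which ignores its size, and the free dissipation of a weakly small residue. Along the way, we show that one-dimensional heat equations are null controllable when the diffusion coefficient is merely measurable in time and space.

## 1 Introduction

### 1.1 Description of the system

Let $\Omega\subset\mathbb R^d$, $d\ge1$, be a smooth bounded connected open set, $\omega\subset\Omega$ a nonempty open set and $T>0$. Given a nonnegative $a\in L^\infty(\mathbb R)$, we put $\Phi(s)=\int_0^sa$, so that formally $\Delta\Phi(y)=\operatorname{div}(a(y)\nabla y)$. We consider

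$$
\begin{cases}
y_t-\Delta\Phi(y)=u\,\mathbb 1_\omega&\text{on }(0,T)\times\Omega,\\
\Phi(y)=0&\text{on }(0,T)\times\partial\Omega,\\
y(0)=y_0&\text{on }\Omega .
\end{cases}\tag{E}
$$

When $a$ is bounded below by a positive constant, (E) describes heat conduction with a temperature-dependent conductivity. When $a$ vanishes on a bounded interval and is a positive constant on each side of it, (E) is the enthalpy form of the two-phase Stefan problem. We ask whether every $y_0$, however large, can be brought to $0$ in every time $T$, however short.

### 1.2 Motivation and existing results

The null controllability of the linear heat equation is due to Lebeau and Robbiano [LR95] and to Fursikov and Imanuvilov [FI96]. Global results are available when the nonlinearity is of lower order and grows slowly, see [FPZ95, FZ00].

Much less is known when the nonlinearity sits in the principal part. For smooth positive $a$, local null controllability was obtained by Beceanu [Bec03] in dimension one and by Liu and Zhang [LZ12] in any dimension. See also [FLM21], and [FLTM26] for coefficients depending on the gradient. With the decay of free solutions, these results handle large data after a waiting time that depends on the datum. To our knowledge, small-time global null controllability has remained open, even for $d=1$ and smooth $a$ between two positive constants.

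A few global results exist in other settings. Díaz and Ramos [DR97] obtained approximate controllability in a weak norm when $\Phi$ is essentially linear at infinity. Coron, Díaz, Drici and Mingazzini [CDDM13] treated the one-dimensional porous medium equation, with boundary controls and a further control acting on the whole interval. For the two-phase Stefan problem, we mention the local one-dimensional result [AFLS22] and the control of the phase-transition region in [Bar21].

The obstacle is the following. If one freezes the coefficient along a large controlled solution, the only bounds on $a(y)$ that do not depend on the control are pointwise bounds. Carleman estimates need Lipschitz coefficients, and unique continuation can fail for Hölder coefficients in dimension three [Mil74]. In dimension one, Alessandrini and Escauriaza [AE08] reached measurable coefficients that do not depend on time. The recent works [Zhu26, WZ26] allow rough time-dependent potentials, with the Laplacian as principal part.

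We take our strategy from Robin's work on generalized Burgers' equations [Rob22], which builds on Marbach [Mar14] and on Coron's return method [Cor07]. There, the system is sent along a very large trajectory chosen in advance, and a comparison principle keeps the solution close to it. The return leaves a residue which is large pointwise but has a small moment. This residue dissipates by itself, and a local result concludes.

For (E), the comparison takes place in $H^{-1}$. We have no space-independent control to bring the system back, so the main new task is to build the reference trajectory. We do so in radial symmetry, where the problem is one-dimensional.

### 1.3 Precise statement of the main results

We use two assumptions.

* **(H1)** There are constants $0<a_0\le a_1$ such that $0\le a\le a_1$ a.e., and $a\ge a_0$ a.e. outside a bounded interval.
* **(H2)** There are $\nu,\gamma>0$ such that $\Phi(s)=\nu s+O(|s|^{1+\gamma})$ as $s\to0$.

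We equip $H^{-1}(\Omega)$ with the norm $\|f\|_{-1}^2=\langle f,(-\Delta)^{-1}f\rangle$. Under (H1), the operator $-\Delta\Phi$ is the subdifferential in $H^{-1}$ of
$$\mathcal E(y)=\int_\Omega\int_0^{y(x)}\Phi(s)\,ds\,dx,$$
whose domain is $L^2(\Omega)$ [Bre71]. The theory of gradient flows [Bre73, Theorems 3.2 and 3.6] then gives the following facts.

For $y_0\in L^2(\Omega)$ and $u\in L^2((0,T)\times\omega)$, system (E) has a unique solution $y\in L^\infty(0,T;L^2)\cap H^1(0,T;H^{-1})$ with $\Phi(y)\in L^2(0,T;H^1_0)$. Moreover $y(t)\in L^2$ for every $t$. If $u=0$, we call the solution *free*. In that case $\mathcal E(y(t))$ is nonincreasing and

$$\|\nabla\Phi(y(t))\|_{L^2}\le t^{-1}\|y_0\|_{-1}.\tag{1}$$

**Theorem 1.** *Assume (H1), and let $T>0$ and $y_0\in L^2(\Omega)$.*

1. *If (H2) holds, there is $u\in L^\infty((0,T)\times\omega)$ such that the solution of (E) satisfies $y(T)=0$.*
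2. *For all $y_1\in L^2(\Omega)$ and $\varepsilon>0$, there is $u\in L^\infty((0,T)\times\omega)$ such that $\|y(T)-y_1\|_{-1}\le\varepsilon$. If $a\ge a_0$ a.e. on $\mathbb R$, the same holds with the $L^2$ norm.*

**Remark.** The function $a$ need not have limits at $\pm\infty$. For the Stefan problem, (H1) holds whatever the diffusivities of the two phases. Assumption (H2) then says that the wall is not kept at the melting temperature.

The one-dimensional estimate behind Theorem 1 also extends the null controllability of [AE08] to time-dependent diffusion coefficients.

**Theorem 2.** *Let $\omega\subset(0,1)$ be a nonempty open interval, $0<T\le1$, and let $A$ be measurable on $(0,T)\times(0,1)$ with $0<a_0\le A\le a_1$. For every $y_0\in L^2(0,1)$, there is a control $u$ such that the solution of*
$$y_t-(Ay_x)_x=u\mathbb 1_\omega,\qquad y(t,0)=y(t,1)=0,\qquad y(0)=y_0$$
*vanishes at time $T$. Moreover $\|u\|_{L^2}\le e^{C/T^3}\|y_0\|_{L^2}$ with $C=C(a_0,a_1,\omega)$.*

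The proof of Theorem 1 has four steps.

* Active stage, first part (Section 2): we build radial trajectories which go from $0$ to a prescribed radial profile in a very short time. They are confined to a ball and forced near its center. No bound on their size is required.
* Active stage, second part (Section 3): we superpose these trajectories on the actual state. By moving their centers, we reach any target up to a residue which is small in $H^{-1}$.
* Passive stage (Section 4): the control is switched off and the residue becomes small in $L^2$.
* Local stage (Section 5): small states are steered exactly to zero.

Theorem 2 is proved in Appendix B.

### 1.4 Preliminaries

#### 1.4.1 Comparison estimate

A *relaxed trajectory* on $(0,\delta)$ is a pair $(z,w)$ with
$$z\in L^2((0,\delta)\times\Omega)\cap H^1(0,\delta;H^{-1}),\qquad w\in L^2(0,\delta;H^1_0).$$
Its *source* is $g=z_t-\Delta w$. We measure the failure of the relation $w=\Phi(z)$ by the *defect*
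$$D(z,w)=\sup_{s\in\mathbb R}\,(\Phi(s)-w)(z-s)\ge0 .$$

**Lemma 3.** *Let $y$ solve (E), and let $(z,w)$ be a relaxed trajectory with source $g$. Then*
$$\|y(\delta)-z(\delta)\|_{-1}\le\|y(0)-z(0)\|_{-1}+\|u\mathbb 1_\omega-g\|_{L^1(0,\delta;H^{-1})}+\Big(2\int_0^\delta\!\!\int_\Omega D(z,w)\Big)^{1/2}.$$
*This remains true if $y$ and $z$ have the same jumps at finitely many times and satisfy their equations in between.*

*Proof.* In both cases $y-z$ belongs to $H^1(0,\delta;H^{-1})$. For a.e. $t$,
$$\frac12\frac{d}{dt}\|y-z\|_{-1}^2=\int_\Omega(\Phi(y)-w)(z-y)+(u\mathbb 1_\omega-g,y-z)_{-1}.$$
The integral is at most $\int_\Omega D(z,w)$, and Gronwall's lemma concludes. ∎

Since $D(z,\Phi(z))=0$, we recover the classical fact that the free flow is a contraction in $H^{-1}$.

#### 1.4.2 Study of the defect

Mollify $s\mapsto\int_0^s\max(a,a_0)$ and subtract the value at $0$. Under (H1), this gives a smooth function $\Psi$, fixed from now on, such that
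$$\Psi(0)=0,\qquad a_0\le\Psi'\le a_1,\qquad M:=\sup|\Phi-\Psi|<\infty .$$

**Lemma 4.** *Under (H1),*
$$D(z,w)\le\frac{(M+|w-\Psi(z)|)^2}{4a_0}.\tag{2}$$
*If (H2) also holds, we may assume $\gamma\le2/d$, and there are $c_0,C>0$ such that*
$$s\Phi(s)\ge c_0s^2,\qquad D(z,\nu z)\le C|z|^{2+2\gamma}\qquad(s,z\in\mathbb R).\tag{3}$$

*Proof.* We have
$$(\Phi(s)-w)(z-s)\le-a_0|z-s|^2+(M+|w-\Psi(z)|)\,|z-s|,$$
which gives (2).

Assume (H2). As $\Phi$ is Lipschitz, the bound $|\Phi(s)-\nu s|\le C|s|^{1+\gamma}$ holds on $\mathbb R$, and it still holds if $\gamma$ is decreased. The function $\Phi(s)/s$ is continuous and positive, tends to $\nu$ at $0$, and has lower limit at least $a_0$ at infinity. This gives $c_0$.

If $(\Phi(s)-\nu z)(z-s)>0$, then $z$ lies between $s$ and $\Phi(s)/\nu$. Hence $|s|\le C|z|$, and the product is at most $|\Phi(s)-\nu s|^2/\nu\le C|z|^{2+2\gamma}$. ∎

## 2 Active stage, first part: a radial reference trajectory

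### 2.1 The control strategy

In this section all balls have the same center, which we take as the origin. Our aim is the following statement.

**Proposition 5.** *Let $0<r<\rho$ with $\overline{B_\rho}\subset\Omega$, and let $\psi\in C_c^\infty(B_\rho)$ be radial. For all $\delta,\eta>0$, there is a relaxed trajectory $(\vartheta,w)$ on $(0,\delta)$ with $\vartheta(0)=0$ and source $f+q$, where $f\in L^2((0,\delta)\times\Omega)$ vanishes outside $B_r$ and*
$$\|\vartheta(\delta)-\psi\|_{-1}+\|q\|_{L^1(0,\delta;H^{-1})}+\|w-\Psi(\vartheta)\|_{L^2((0,\delta)\times\Omega)}\le\eta .$$

As in [FPZ95], we combine a fixed point argument with a unique continuation property. Choose $R>\rho$ with $\overline{B_R}\subset\Omega$, and set
$$Q=(0,\delta)\times B_R,\qquad S=(0,\delta)\times(B_R\setminus\overline{B_\rho}),$$
$$W=L^2(0,\delta;H_0^1(B_R))\cap H^1(0,\delta;H^{-1}(B_R)).$$
For a measurable $A:Q\to[a_0,a_1]$ and $F\in L^2(Q)$, let $y_{A,F}\in W$ solve
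$$y_t-\operatorname{div}(A\nabla y)=F,\qquad y(0)=0.$$
For $\kappa\in(0,1)$, let $\lambda_\kappa$ equal $\kappa$ on $B_r$ and $1$ elsewhere. We define
$$J_{A,\kappa}(F)=\int_Q\lambda_\kappa F^2+\int_S y_{A,F}^2+\|y_{A,F}(\delta)-\psi\|_{L^2}^2 .$$
This functional is strictly convex and coercive, so it has a unique minimizer. The minimum is at most $J_{A,\kappa}(0)=\|\psi\|_{L^2}^2$. By uniqueness, the minimizer is radial when $A$ is radial.

**Lemma 6.** *For each $\kappa$, there are radial $y_\kappa\in W$ and $F_\kappa\in L^2(Q)$ such that, with $A_\kappa=\Psi'(y_\kappa)$, the function $F_\kappa$ minimizes $J_{A_\kappa,\kappa}$ and $y_\kappa=y_{A_\kappa,F_\kappa}$.*

*Proof.* To a radial $v\in L^2(Q)$ we associate $y_{A,F}$, where $A=\Psi'(v)$ and $F$ minimizes $J_{A,\kappa}$. Since $\kappa\|F\|_{L^2}^2\le\|\psi\|_{L^2}^2$, the range of this map is bounded in $W$. It is therefore relatively compact in $L^2(Q)$.

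Let us check continuity. If $v_n\to v$, then along a subsequence $A_n\to A$ a.e. and the minimizers $F_n$ converge weakly to some $F$. Hence $y_{A_n,F_n}\to y_{A,F}$ weakly in $W$ and strongly in $L^2(Q)$. For fixed $G$, we have $y_{A_n,G}\to y_{A,G}$ strongly in $W$, because $(A_n-A)\nabla y_{A,G}\to0$ in $L^2$. Thus
$$J_{A,\kappa}(F)\le\liminf J_{A_n,\kappa}(F_n)\le\lim J_{A_n,\kappa}(G)=J_{A,\kappa}(G).$$
So $F$ is the minimizer of $J_{A,\kappa}$, and the map is continuous. Schauder's theorem gives a fixed point. ∎

We must show that the minimum tends to $0$ with $\kappa$. Nothing is known about $A_\kappa$ in this limit except that $a_0\le A_\kappa\le a_1$.

### 2.2 Propagation of smallness in dimension one

We consider weak solutions of
$$p_t=(A(t,x)p_x)_x,\qquad A\text{ measurable},\quad a_0\le A\le a_1.\tag{4}$$
The classical facts we use are recalled in Appendix A.

**Lemma 7.** *Let $\tau\in(0,1]$, $\ell\in(0,1)$ and $m>0$. Let $p\in L^2(0,3\tau;H^1(0,1))$ be a solution of (4) which is continuous on $[0,3\tau]\times[0,1]$. Assume that $\max|p(3\tau,\cdot)|\ge m$ and that*
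$$\text{either }\ p(\cdot,1)=0\ \text{ on }[0,3\tau],\qquad\text{or }\ |p(\cdot,1)|\ge m\ \text{ on }[0,3\tau].\tag{5}$$
*Then, with $C=C(a_0,a_1,\ell)$,*
$$m^2\le e^{C/\tau^3}\ \sup_{[0,3\tau]\times[0,1]}|p|\ \sup_{[0,3\tau]\times[0,\ell]}|p| .$$

Two classical ideas enter the proof: the number of sign changes does not increase (Sturm, see [Ang88]), and solutions decay quickly in narrow regions (Landis [Lan98]). They show that $p$ has only $O(\sqrt k)$ sign changes of amplitude $2^{-k}$. We then show that, on average in time, $|p|$ needs a distance at least $c/\sqrt k$ to pass from one dyadic level to the next. These distances are not summable, so only boundedly many levels fit in the interval.

*Proof.* We normalize $\sup|p|=1$. Let $k_0\ge1$ be the integer such that $2^{-k_0}<m\le2^{1-k_0}$. We claim that every integer $k_1\ge k_0$ such that
$$|p|<2^{-k_1-2}\quad\text{on }[0,3\tau]\times[0,\ell]\tag{6}$$
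satisfies $k_1\le2k_0+C\tau^{-3}$. The lemma follows, since (6) must then fail for the first integer above this bound.

Assume (6). Fix $k\in\{k_0,\dots,k_1\}$ and put $\theta=2^{-k}$. Choose $n$ so large that $\mu=\tau/n$ satisfies
$$|p(t,x)-p(t',x)|\le\theta/8\qquad\text{whenever }|t-t'|\le\mu .$$
Let $t_j=j\mu$ for $0\le j\le3n$. A *chain* at time $t_j$ is a family $x_1<\dots<x_N$ in $[0,1]$, with alternating signs $\sigma_i\in\{\pm1\}$, such that $\sigma_ip(t_j,x_i)\ge\theta$. Let $N_j$ be the maximal length of such a chain. It is finite by continuity, and $N_{3n}\ge1$.

**Step 1: chains can be followed backward.** We show that every chain $(x_i)$ at time $t_j$, $j\ge1$, has a *predecessor*. By this we mean a chain $(x_i')$ at time $t_{j-1}$, with the same length and signs, such that
$$\sigma_ip(t_{j-1},\cdot)\ge\theta/2\quad\text{between }x_i\text{ and }x_i'.\tag{7}$$

Let $I_i$ be the connected component of $\{x:\sigma_ip(t_j,x)\ge3\theta/4\}$ containing $x_i$. These closed intervals are disjoint and ordered, and $0\notin I_i$ by (6). On $[t_{j-1},t_j]\times I_i$ we have $\sigma_ip\ge5\theta/8$.

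If $1\in I_i$, we are in the second case of (5), and we take $x_i'=1$. Otherwise $\sigma_ip(t_j,\cdot)=3\theta/4$ at both ends of $I_i$. Then $\sigma_ip\le7\theta/8$ on the lateral sides of $[t_{j-1},t_j]\times I_i$, and the maximum principle gives $x_i'\in I_i$ with $\sigma_ip(t_{j-1},x'_i)\ge\theta$.

In particular, $N_{j-1}\ge N_j\ge1$.

**Step 2: chains are short.** We prove that $N:=N_{2n}$ satisfies
$$N\le C\tau^{-1/2}\big(k+\log(1/\tau)\big)^{1/2}.\tag{8}$$
We may assume $N\ge3$. Take a chain of length $N$ at time $t_{2n}$ and its successive predecessors. Denote by $(x_i^j)$ the chain so obtained at time $t_j$. For $1<i<N$, set
$$v_i=(\sigma_ip)_+,\qquad l_i^j=x_{i+1}^j-x_{i-1}^j,\qquad E_i^j=\int_{x_{i-1}^j}^{x_{i+1}^j}v_i(t_j,x)^2\,dx .$$

The function $v_i$ vanishes on the lateral sides of $[t_{j-1},t_j]\times[x^j_{i-1},x^j_{i+1}]$. On this rectangle we therefore have
$$\frac d{dt}\int v_i^2\le-2a_0\int(\partial_xv_i)^2 .$$
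By (7), $v_i(t_{j-1},\cdot)$ vanishes between $x^j_{i\pm1}$ and $x^{j-1}_{i\pm1}$. Hence the integral of $v_i^2$ over the bottom side equals $E_i^{j-1}$.

We bound the dissipation from below in two ways. The first is Poincaré's inequality. The second is $\int(\partial_xv_i)^2\ge\theta^2/4$, which holds because $v_i(t,x_i^j)\ge\theta/2$. They give
$$E_i^j\le\exp\big(-2a_0\pi^2\mu\,(l_i^j)^{-2}\big)E_i^{j-1},\qquad E_i^{j-1}-E_i^j\ge a_0\theta^2\mu/2 .$$
Summing the second inequality over $n<j\le2n$ gives $E_i^n\ge a_0\theta^2\tau/2$. Since $E_i^0\le1$, the first one then yields
$$2a_0\pi^2\mu\sum_{j=1}^n(l_i^j)^{-2}\le\log\frac{2}{a_0\theta^2\tau}.$$
For each $j$ we have $\sum_il_i^j\le2$. By convexity, the mean of $(l_i^j)^{-2}$ over $i$ is at least $(N-2)^2/4$. Averaging the last inequality over $i$ proves (8).

**Step 3: distance between two levels.** For $t\in[2\tau,3\tau]$, define
$$X_k(t)=\min\{x:|p(t,x)|\ge2^{-k-1}\},\qquad g_k=X_k-X_{k+1}.$$
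The functions $X_k$ and $X_{k+1}$ are well defined since $N_j\ge1$. They are lower semicontinuous, and $\ell<X_{k+1}<X_k$ by (6). We prove that
$$\int_{2\tau}^{3\tau}\frac{dt}{g_k(t)}\le CN.\tag{9}$$

Choose chains of maximal length at the times $t_{3n},t_{3n-1},\dots,t_{2n}$, in this order. Whenever $N_{j-1}=N_j$, we take a predecessor of the chain already chosen at $t_j$. Let $b_j$ be the first point of the chain at $t_j$ and $\sigma^j$ its sign. By maximality, $\sigma^jp(t_j,\cdot)>-\theta$ on $[0,b_j]$. On the rectangle $R_j=[t_{j-1},t_j]\times[0,b_j]$, the function
$$V_j=(\theta/2-\sigma^jp)_+$$
therefore satisfies $0\le V_j\le2\theta$. It vanishes on the right side of $R_j$.

Put $\zeta(x)=\min(x/\ell,1)$ and
$$G_j(t)=\int_0^{b_j}\zeta^2V_j^2\,dx\in[0,4\theta^2].$$
The energy identity (13) and Young's inequality give
$$a_0\iint_{R_j}\zeta^2(\partial_xV_j)^2\le G_j(t_{j-1})-G_j(t_j)+16a_1\theta^2\mu/\ell .$$
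If $N_{j-1}=N_j$, then (7) gives $G_j(t_{j-1})=G_{j-1}(t_{j-1})$. There are at most $N-1$ other indices $j\in(2n,3n]$. The sum over $j$ thus telescopes up to $N$ terms of size at most $4\theta^2$, and
$$\sum_{j=2n+1}^{3n}\iint_{R_j}\zeta^2(\partial_xV_j)^2\le CN\theta^2 .\tag{10}$$

For $t\in[t_{j-1},t_j]$, the interval $(X_{k+1}(t),X_k(t))$ is contained in $(\ell,b_j)$. On it, $\zeta=1$ and $|p|<\theta/2$, so $|\partial_xV_j|=|p_x|$. The values of $|p|$ at its ends are $\theta/4$ and $\theta/2$. Hence
$$\int_0^{b_j}\zeta^2(\partial_xV_j)^2\,dx\ge\frac{\theta^2}{16\,g_k(t)},$$
and (10) implies (9).

**Step 4: summation over the levels.** By (8), (9) and the Cauchy–Schwarz inequality,
$$\int_{2\tau}^{3\tau}g_k\,dt\ge c\,\tau^{5/2}\big(k+\log(1/\tau)\big)^{-1/2}.$$
The functions $g_k$ do not depend on the time discretization, and $\sum_{k=k_0}^{k_1}g_k\le1$. Therefore
$$\sum_{k=k_0}^{k_1}\big(k+\log(1/\tau)\big)^{-1/2}\le C\tau^{-3/2}.$$
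If $k_1\ge\max(2k_0,\log(1/\tau))$, the left side is at least $\sqrt{k_1/8}$, so $k_1\le C\tau^{-3}$. In the opposite case the claim is immediate. ∎

**Corollary 8.** *Let $I'\subset I$ be nonempty bounded open intervals. Let $p_n$ solve (4) on $(0,\delta)\times I$, with coefficients $A_n$ satisfying the same bounds. If $(p_n)$ is bounded in $L^2$ and tends to $0$ in $L^2((0,\delta)\times I')$, then $p_n\to0$ locally uniformly on $(0,\delta)\times I$.*

*Proof.* By the interior Hölder estimate, $(p_n)$ is relatively compact for locally uniform convergence. Let $p$ be a limit point. It vanishes on $(0,\delta)\times I'$.

Suppose that $p(t^*,x^*)\neq0$. After a reflection, we may assume that $x^*$ lies to the right of $I'$. Fix $x_*\in I'$. Along the subsequence, and for large $n$, we have $|p_n(\cdot,x^*)|\ge m>0$ on a fixed short interval around $t^*$.

We apply Lemma 7 on this time interval, after mapping $[x_*,x^*]$ affinely onto $[0,1]$ and taking $\ell$ small. The constants do not depend on $n$. The first supremum stays bounded and the second tends to $0$, a contradiction. ∎

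### 2.3 Proof of Proposition 5

Let $y_\kappa,F_\kappa,A_\kappa$ be given by Lemma 6, and put $J_\kappa=J_{A_\kappa,\kappa}(F_\kappa)$. Let $p_\kappa\in W$ be the radial solution of
$$-\partial_tp_\kappa-\operatorname{div}(A_\kappa\nabla p_\kappa)=-y_\kappa\mathbb 1_S,\qquad p_\kappa(\delta)=\psi-y_\kappa(\delta).$$
The Euler–Lagrange equation states that, for all $G\in L^2(Q)$,
$$\int_Q\lambda_\kappa F_\kappa G+\int_Sy_\kappa\,y_{A_\kappa,G}+\int_{B_R}(y_\kappa(\delta)-\psi)\,y_{A_\kappa,G}(\delta)=0 .$$
By duality it gives $p_\kappa=\lambda_\kappa F_\kappa$. With $G=F_\kappa$, it gives
$$J_\kappa=\int_{B_R}p_\kappa(\delta)\,\psi .\tag{11}$$
Since $J_\kappa\le\|\psi\|_{L^2}^2$, the family $(p_\kappa)$ is bounded in $W$, and
$$\int_0^\delta\!\!\int_{B_r}p_\kappa^2\le\kappa\|\psi\|_{L^2}^2 .$$

Write $p_\kappa(t,x)=P_\kappa(\delta-t,|x|^d)$. In the variable $\xi=|x|^d\in((r/2)^d,\rho^d)$, the function $P_\kappa$ solves an equation of the form (4) with coefficient $d^2\xi^{2-2/d}A_\kappa$. This coefficient lies between two positive constants independent of $\kappa$. By Corollary 8, $p_\kappa\to0$ in $L^2_{\rm loc}((0,\delta)\times B_\rho)$ as $\kappa\to0$.

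The functions $t\mapsto\int p_\kappa(t)\psi$ are bounded in $H^1(0,\delta)$ and tend to $0$ in $L^2_{\rm loc}(0,\delta)$. They therefore tend to $0$ uniformly, and (11) shows that $J_\kappa\to0$.

It remains to cut off. Take $\chi\in C_c^\infty(B_R;[0,1])$ equal to $1$ near $\overline{B_\rho}$. We set
$$\vartheta=\chi y_\kappa,\qquad w=\chi\Psi(y_\kappa),\qquad f=F_\kappa\mathbb 1_{B_r},$$
extended by zero. Since $\partial_ty_\kappa-\Delta\Psi(y_\kappa)=F_\kappa$, the source of $(\vartheta,w)$ is $f+q$, with
$$q=\chi F_\kappa\mathbb 1_{B_R\setminus B_r}-2\operatorname{div}(\Psi(y_\kappa)\nabla\chi)+\Psi(y_\kappa)\Delta\chi .$$
Moreover $|w-\Psi(\vartheta)|\le2a_1|y_\kappa|\mathbb 1_S$ and $\vartheta(\delta)-\psi=\chi(y_\kappa(\delta)-\psi)$. The three quantities in Proposition 5 are thus $O(\sqrt{J_\kappa})$, and it suffices to take $\kappa$ small. ∎

## 3 Active stage, second part: toward any target up to a weak residue

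We now return to (E), with no symmetry assumption.

**Proposition 9.** *Assume (H1). For all $T,\varepsilon>0$ and $y_0,y_1\in L^2(\Omega)$, there is $u\in L^\infty((0,T)\times\omega)$ such that $\|y(T)-y_1\|_{-1}\le\varepsilon$.*

We enlarge step by step the set of directions in which the state can be moved quickly, as in the saturation method of Agrachev and Sarychev [AS05].

Let $\mathcal J$ be the set of $\psi\in L^2(\Omega)$ with the following property: for all $y_0\in L^2(\Omega)$ and $\varepsilon>0$, there are $\delta\in(0,\varepsilon)$ and $u\in L^\infty((0,\delta)\times\omega)$ such that
$$\|y(\delta)-y_0-\psi\|_{-1}<\varepsilon .$$
By concatenation, $\mathcal J$ is stable under addition. It is also closed in $L^2(\Omega)$ for the $H^{-1}$ norm. We call an open set $O\subset\Omega$ *effective* if $C_c^\infty(O)\subset\mathcal J$.

The set $\omega$ is effective. Indeed, given $\psi\in C_c^\infty(\omega)$, take $u=\psi/\delta$ and compare $y$ with $(z,w)=(y_0+t\psi/\delta,\,0)$. By Lemma 3 and (2), the error is $O(\sqrt\delta)$.

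**Lemma 10.** *Let $O$ be effective, $c\in O$ and $\overline{B(c,\rho)}\subset\Omega$. Every $\psi\in C_c^\infty(B(c,\rho))$ which is radial about $c$ belongs to $\mathcal J$.*

*Proof.* Fix $y_0$ and $\varepsilon$, and choose $r<\rho$ with $B(c,r)\subset O$. For $\delta,\eta$ to be chosen, take $\vartheta,w,f,q$ from Proposition 5.

The force $f$ need not be supported in $\omega$, so we first replace it by jumps. Choose $n$ with $\sqrt{\delta/n}\,\|f\|_{L^2}\le1$, and set
$$t_j=j\delta/n,\qquad\psi_j=\int_{t_{j-1}}^{t_j}f\,dt\qquad(1\le j\le n).$$
Each $\psi_j$ is an $L^2$ limit of elements of $C_c^\infty(O)$, so $\psi_j\in\mathcal J$.

Let $\tilde y$ start from $y_0$, evolve freely on each $[t_{j-1},t_j)$, and jump by $\psi_j$ at time $t_j$. We compare it with
$$z(t)=y_0+\vartheta(t)-\int_{t_{j-1}}^tf\quad\text{for }t\in[t_{j-1},t_j),\qquad z(\delta)=y_0+\vartheta(\delta).$$
The function $z$ has the same initial value and the same jumps as $\tilde y$. Between the jumps, $z_t-\Delta w=q$. Moreover,
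$$|w-\Psi(z)|\le|w-\Psi(\vartheta)|+a_1|z-\vartheta|,\qquad\|z(t)-\vartheta(t)\|_{L^2}\le\|y_0\|_{L^2}+1 .$$
Lemma 3 and (2) then give
$$\|\tilde y(\delta)-y_0-\psi\|_{-1}\le C\big(\eta+\sqrt\delta\,(1+\|y_0\|_{L^2})\big).\tag{12}$$
The constant $C$ depends only on $a$ and $\Omega$. In particular, it does not depend on the size of $\vartheta$. We choose $\delta<\varepsilon/2$ and $\eta$ so that the right side of (12) is less than $\varepsilon/2$.

Finally, we replace each jump $\psi_j$ by a control in $\omega$ which realizes it from the current state, with error and duration less than $\varepsilon/(2n)$. The free evolutions in between are contractions, so the errors add up to less than $\varepsilon/2$. The total duration is less than $\varepsilon$. ∎

**Lemma 11.** *If $O$ is effective, $x_0\in O$ and $0<\rho<\operatorname{dist}(x_0,\partial\Omega)$, then $B(x_0,\rho)$ is effective.*

*Proof.* We use the argument of Helgason's support theorem [Hel99, Chapter I]. Let $U\subset O$ be an open ball around $x_0$ such that $\overline{B(c,\rho)}\subset\Omega$ for all $c\in U$. Let $Y$ be the linear span of the functions
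$$x\mapsto\phi(|x-c|^2),\qquad c\in U,\quad\phi\in C^\infty(\mathbb R),\quad\operatorname{supp}\phi\subset(-\infty,\rho^2).$$
By Lemma 10 and additivity, $Y\subset\mathcal J$.

Let $g\in L^2(\Omega)$ be orthogonal to $Y$. If $\phi$ is as above, so is $s\mapsto-\int_s^\infty\phi$. Writing the orthogonality for this primitive and differentiating in $c_i$, we obtain
$$\int_\Omega g(x)\,(x_i-c_i)\,\phi(|x-c|^2)\,dx=0 .$$
Hence $x_ig$ is also orthogonal to $Y$. By induction, $g\,\phi(|\cdot-x_0|^2)$ is orthogonal to all polynomials. It follows that $g=0$ on $B(x_0,\rho)$.

This applies in particular to $g\in H_0^1(\Omega)$. By the Hahn–Banach theorem, $C_c^\infty(B(x_0,\rho))$ lies in the $H^{-1}$ closure of $Y$, hence in $\mathcal J$. ∎

*Proof of Proposition 9.* The union $O^*$ of all effective sets is effective, by a partition of unity. It contains $\omega$, and Lemma 11 shows that it is relatively closed in $\Omega$. As $\Omega$ is connected, $O^*=\Omega$. Therefore $\mathcal J=L^2(\Omega)$.

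Let $\hat y$ be the free solution starting from $y_1$. Choose $T'\in(0,T)$ such that $\|\hat y(t)-y_1\|_{-1}\le\varepsilon/2$ on $[0,T']$. We apply no control until time $T-T'$. We then realize the jump $y_1-y(T-T')$ with error less than $\varepsilon/2$, in a time less than $T'$, and switch the control off. The contraction property concludes. ∎

## 4 Passive stage: dissipation of the residue

The residue $y(T)-y_1$ left by Proposition 9 may be large in $L^2$. As with the boundary residue of [Rob22], its weak smallness is enough for it to dissipate in a short time.

**Proposition 12.** *Assume (H1), and let $y,\hat y$ be free solutions with data $y_0,\hat y_0$.*

1. *Under (H2), $\ \|y(t)\|_{L^2}^2\le(c_0t)^{-1}\|y_0\|_{-1}^2$.*
2. *If $a\ge a_0$ a.e., then*
$$\|y(t)-\hat y(t)\|_{L^2}^2\le(a_0t)^{-1}\big(\|y_0\|_{-1}+\|\hat y_0\|_{-1}\big)\|y_0-\hat y_0\|_{-1}.$$

*Proof.* We have
$$\frac12\frac d{dt}\|y\|_{-1}^2=-\int_\Omega y\Phi(y)\le-\mathcal E(y).$$
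Since $\mathcal E(y)$ is nonincreasing, $2t\,\mathcal E(y(t))\le\|y_0\|_{-1}^2$. By (3), $2\mathcal E(y)\ge c_0\|y\|_{L^2}^2$, which proves the first point.

For the second point, we write at time $t$
$$a_0\|y-\hat y\|_{L^2}^2\le\int_\Omega(\Phi(y)-\Phi(\hat y))(y-\hat y)\le\|\nabla\Phi(y)-\nabla\Phi(\hat y)\|_{L^2}\,\|y-\hat y\|_{-1},$$
and we use (1) and the contraction property. ∎

*Proof of the second statement of Theorem 1.* The $H^{-1}$ assertion is Proposition 9. Suppose that $a\ge a_0$ a.e. The free solution $\hat y$ starting from $y_1$ then belongs to $L^2(0,T;H_0^1)\cap H^1(0,T;H^{-1})$, so it is continuous in $L^2$.

Choose $t_0\in(0,T)$ with $\|\hat y(t_0)-y_1\|_{L^2}\le\varepsilon/2$. We use Proposition 9 to make $\|y(T-t_0)-y_1\|_{-1}$ small, and apply no control afterwards. If this error is small enough, Proposition 12 gives $\|y(T)-\hat y(t_0)\|_{L^2}\le\varepsilon/2$. ∎

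## 5 Local stage: exact null controllability

The local results quoted in Section 1.2 require a smooth positive coefficient, so we give a direct proof. It is a time iteration with superlinear convergence, a known scheme for which we refer to [Mar26].

**Lemma 13.** *Assume (H1) and (H2), and let $T\in(0,1]$. There is $\eta>0$ such that every $y_0\in L^2(\Omega)$ with $\|y_0\|_{-1}\le\eta$ is steered to $0$ in time $T$ by a bounded control.*

*Proof.* For $k\ge0$, let
$$T_k=\frac{T}{2(k+1)(k+2)},\qquad s_k=2\sum_{j<k}T_j,$$
so that $s_k\to T$. Suppose that the control is defined up to time $s_k$, and put $\varepsilon_k=\|y(s_k)\|_{-1}$.

We first wait for a time $T_k$. By Proposition 12,
$$\|y(s_k+T_k)\|_{L^2}\le(c_0T_k)^{-1/2}\varepsilon_k .$$
On $(s_k+T_k,s_{k+1})$, we apply the control $u_k$ of (15), which steers this state to zero for the linear equation $z_t-\nu\Delta z=u_k\mathbb 1_\omega$.

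The pair $(z,\nu z)$ is a relaxed trajectory with the same initial value and source as $y$. By Lemma 3 and (3),
$$\varepsilon_{k+1}\le C\|z\|_{L^{2+2\gamma}}^{1+\gamma}.$$
Since $\gamma\le2/d$, the energy estimate for $z$ and (16) bound this norm by $C(\|y(s_k+T_k)\|_{L^2}+\|u_k\|_{L^\infty})$. There is thus a constant $K$, independent of $k$ and $y_0$, such that
$$\|u_k\|_{L^\infty}\le e^{K(k+1)^2}\varepsilon_k,\qquad\varepsilon_{k+1}\le e^{K(k+1)^2}\varepsilon_k^{1+\gamma}.$$
Iterating, we get
$$\varepsilon_k\le(e^{K'}\varepsilon_0)^{(1+\gamma)^k},\qquad K'=K\sum_{j\ge1}j^2(1+\gamma)^{-j}.$$
With $\eta=e^{-K'-1}$, this gives $\varepsilon_k\le\exp(-(1+\gamma)^k)$. The controls $u_k$ are then uniformly bounded. The solution associated with their concatenation is continuous in $H^{-1}$ on $[0,T]$, so $y(T)=0$. ∎

*Proof of the first statement of Theorem 1.* As $0$ is an equilibrium, we may assume $T\le1$. Let $\eta$ be given by Lemma 13 for the time $T/2$. We apply Proposition 9 on $(0,T/2)$ with $y_1=0$ and $\varepsilon=\eta$, and then Lemma 13 on $(T/2,T)$. ∎

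## 6 Conclusion and open problems

Theorem 1 answers the global controllability question for bounded diffusivities which do not degenerate at infinity. Three questions remain outside the reach of the proof.

Does approximate controllability hold when $a$ is unbounded, for instance for the porous medium equation? Estimate (12) uses the upper bound on $a$. Without it, a large reference trajectory can displace the state on which it is superposed.

What happens for anisotropic or $x$-dependent diffusions when $d\ge2$? Rotation invariance is what reduces Proposition 5 to dimension one.

What is the cost of the control? Our proof of Theorem 1 gives no estimate. In Theorem 2, we do not know whether $e^{C/T^3}$ can be improved to the usual $e^{C/T}$.

## Appendix A. Classical linear estimates

For the first two items we refer to [LSU68, Chapter III]. Their constants depend on $A$ only through $a_0$ and $a_1$.

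**Energy identity.** Let $p\in L^2_tH^1_x$ solve (4) on a rectangle and be continuous on its closure. Let $v=(\pm p-c)_+$ with $c\in\mathbb R$, and let $\zeta(x)$ be Lipschitz. If on each lateral side either $\zeta$ or $v$ vanishes, then
$$\frac d{dt}\int\zeta^2v^2\,dx=-2\int A\,v_x\,(\zeta^2v)_x\,dx.\tag{13}$$
The weak maximum principle follows by taking $\zeta=1$.

**De Giorgi–Nash–Moser estimates.** On compact subsets, a Hölder norm of a solution of (4) is bounded by a constant times its $L^2$ norm. For $I'\Subset I$ and $0<h\le1$,
$$\sup_{[s+h/2,\,s+h]\times I'}|p|\le Ch^{-3/4}\|p\|_{L^2((s,s+h)\times I)}.\tag{14}$$
Under homogeneous Dirichlet conditions on $(0,1)$, the solution is continuous up to the boundary for positive times, and $\|p(s+h)\|_{L^\infty}\le Ch^{-1/4}\|p(s)\|_{L^2}$.

**Control of the heat equation** [FZ00, Theorem 3.1]. Let $0<\tau\le1$ and $z_0\in L^2(\Omega)$. There is a control $u$ steering the Dirichlet solution of $z_t-\nu\Delta z=u\mathbb 1_\omega$ from $z_0$ to $0$ in time $\tau$, with
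$$\|u\|_{L^\infty}\le e^{C/\tau}\|z_0\|_{L^2},\qquad C=C(\Omega,\omega,\nu).\tag{15}$$

**Parabolic embedding** [LSU68, Chapter II]. For functions vanishing on $\partial\Omega$,
$$\|z\|_{L^{2+4/d}_{t,x}}\le C(d)\big(\|z\|_{L^\infty_tL^2_x}+\|\nabla z\|_{L^2_{t,x}}\big).\tag{16}$$

## Appendix B. Proof of Theorem 2

By duality and time reversal, it is enough to prove that Dirichlet solutions of (4) satisfy
$$\|p(T)\|_{L^2}^2\le e^{C/T^3}\int_0^T\!\!\int_\omega p^2 .\tag{17}$$

Fix an open interval $\omega'\Subset\omega$ with midpoint $c$, and let $0\le s<s+h\le T$. The maximum $m$ of $|p(s+h,\cdot)|$ is attained in $[0,c]$ or in $[c,1]$. We map that interval affinely onto $[0,1]$, sending $c$ to $0$, and apply Lemma 7 on $[s+h/2,s+h]$. The two suprema are bounded by the $L^2$–$L^\infty$ estimate and by (14). We obtain
$$\|p(s+h)\|_{L^2}^2\le e^{K/h^3}\,\|p(s)\|_{L^2}\,\|p\|_{L^2((s,s+h)\times\omega)},$$
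with $K=K(a_0,a_1,\omega)$. Young's inequality turns this into
$$e^{-3K/h^3}\|p(s+h)\|_{L^2}^2-e^{-4K/h^3}\|p(s)\|_{L^2}^2\le\int_s^{s+h}\!\!\int_\omega p^2 .$$

We conclude with the telescoping argument of [Mil10]. Let $\beta=(3/4)^{1/3}$, $s_j=\beta^jT$ and $h_j=s_j-s_{j+1}$, so that $4/h_j^3=3/h_{j+1}^3$. Summing the last inequality over $(s,h)=(s_{j+1},h_j)$, $j\ge0$, gives (17). ∎
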